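\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsfonts,amsthm}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}

\title{Strong convergence and spectral gap for random coverings of Klein surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\bf Abstract}

A Hurwitz number of a Klein surface is the total mass of a measure on coverings with prescribed ramification. We study a random covering of large degree. The base is an arbitrary compact hyperbolic two-dimensional orbifold. It may be nonorientable and may have cone points, mirrors and corners.

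We prove that for all balanced ramification data the monodromy representation converges strongly to the regular representation. Hence the first new eigenvalue of the Laplacian tends to the optimal value $1/4$. Magee, Puder and van Handel proved this for unramified coverings of closed orientable surfaces.

In particular, uniformly random permutation representations converge strongly for every cocompact Fuchsian group and every nonorientable hyperbolic surface group.
\\{\it Key words:} Hurwitz numbers, Klein surface, strong convergence, spectral gap.
\\MSC: 57M12, 20H10, 20C30, 60B20, 58J50

\tableofcontents

\section{Introduction}

Hurwitz numbers count ramified coverings of a surface, a covering being weighted by the inverse order of its automorphism group. Alexeevski and Natanzon \cite{AN} extended them to Klein surfaces, the quotients of real algebraic curves by complex conjugation. The ramification is then given by Young diagrams at interior points and by dihedral Young diagrams (conjugacy classes of pairs of involutions) at boundary points. The resulting numbers are correlators of a Klein topological field theory. This theory tells how many coverings there are. In this paper we use it to find what almost all of them look like.

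Let $\Gamma$ be a cocompact discrete group of isometries of the hyperbolic plane $\HH$. Rotations, reflections and glide reflections are allowed. The quotient $\Omega=\HH/\Gamma$ is a Klein surface with special points, and its $n$-sheeted coverings in the orbifold sense correspond to homomorphisms $\phi:\Gamma\to S_n$. The {\it type} of $\phi$ consists of its restrictions to finite subgroups, each up to conjugacy. These are the ramification data of \cite{AN}. The Hurwitz weights correspond to the uniform measure on the homomorphisms of a given type.

Let $\varrho$ be the representation of $\Gamma$, through $\phi$, on the vectors of $\mathbb C^n$ with zero sum. Let $\reg$ be the regular representation on $\ell^2(\Gamma)$. One says that $\varrho$ {\it converges strongly} if
$$\|\varrho(x)\|\longrightarrow\|\reg(x)\|\quad\text{in probability, for every }x\in\mathbb C[\Gamma].$$
This property controls at once the spectra of all operators lifted from the base.

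Strong convergence of random permutation representations of free groups is due to Bordenave and Collins \cite{BC}. Hide and Magee \cite{HM} used it to construct closed hyperbolic surfaces with first eigenvalue tending to $1/4$. For closed orientable surface groups, the local statistics were found in \cite{MP}, the gap $3/16$ was obtained in \cite{MNP}, and strong convergence was proved by Magee, Puder and van Handel \cite{MPH}. For Fuchsian groups, the number of homomorphisms was studied in \cite{LiS,MSP}. Local statistics for free products, with finite factors allowed, were obtained in \cite{PZ}.

We prove (theorem \ref{main}) that {\it strong convergence holds for every $\Gamma$ and every sequence of balanced types}. Balanced means that a finite subgroup $K$ has $O(n^{1/|K|})$ fixed points, that a reflection has either none or of order $\sqrt n$ of them, and that the necessary parity condition holds. This includes smooth closed surfaces covering $\Omega$, and also coverings by real curves with real points. For orientable surface groups the theorem is that of \cite{MPH}. In all other cases it is, as far as we know, new. It has the following consequences.

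$(A)$ The first new eigenvalue of a random covering of balanced type tends to $1/4$.

$(B)$ If $\Gamma$ has no reflections, then a uniformly random element of the whole set $\Hom(\Gamma,S_n)$ converges strongly. This covers all cocompact Fuchsian groups, including triangle groups, and all nonorientable hyperbolic surface groups.

$(C)$ A surface glued at random from regular hyperbolic $p$-gons, $q$ around each vertex, has first eigenvalue tending to $1/4$.

The outer scheme of the proof is taken from \cite{MPH}. We truncate the character expansion of the field theory and apply the polynomial method of Chen, Garza-Vargas, Tropp and van Handel \cite{CGTV}. In \cite{MPH} the input for this scheme comes from the analysis of orientable surfaces in \cite{MP,MNP}. We do not use that analysis, and supply three other ingredients. The first is a bound for the amplitude of a boundary special point (theorem \ref{angle}). It is an analog for pairs of involutions of the Fomin--Lulov character bound \cite{FL}. The second is a short computation of the leading term of a loop correlator, valid for all orbifolds (theorems \ref{euler} and \ref{leading}). The third is an interpolation between ramification types (theorem \ref{master}).

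The use of traceless tensors in the Weingarten calculus is due to Magee \cite{Ma} for unitary groups and to Cassidy \cite{Ca} for symmetric groups. Our addition is to sum first over all Young diagrams of a given level. This closes up the Weingarten diagrams by discs and reduces the estimate to the Riemann--Hurwitz formula.

Section 2 contains the estimates for symmetric groups, and section 3 the necessary geometry of $\Gamma$. In section 4 we write the Hurwitz field theory on a lattice and prove the main theorem. Statements $(A)$--$(C)$ are derived in section 5.

The letters $C,c$ denote positive constants that may change from line to line. They depend on the data that are fixed ($\Gamma$, $M$, $\eps$), but not on $n$, on the type, or on a Young diagram. The degree $n$ is always assumed to be large.

\section{Representations of symmetric groups}

In this section we describe the irreducible representations with a long first row (subsections 2.1, 2.2). Then we estimate the amplitudes of interior special points (subsection 2.3) and of boundary special points (subsection 2.4).

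\subsection{Level of a Young diagram}

Let $V_\lambda$ be the irreducible real orthogonal representation of $S_n$ with diagram $\lambda$, character $\chi_\lambda$ and dimension $d_\lambda$. The {\it level} of $\lambda$ is $t=n-\max(\lambda_1,\lambda_1')$. Let $(a_1,\dots,a_r\,|\,b_1,\dots,b_r)$ be its Frobenius coordinates. For $t\ge1$ and fixed $\eps>0$,
\begin{equation}\label{dim}
d_\lambda\ge(en/t)^{ct},\qquad \frac{n!}{\prod a_i!\,b_i!}\le Cn\,d_\lambda^{1+\eps}.
\end{equation}
The first inequality combines two bounds from \cite[\S2]{LiS}: $d_\lambda\ge\binom{n-t}t$ for $t\le n/2$, and $d_\lambda\ge e^{cn}$ for $t\ge n/4$. The second is \cite[Theorem 2.2]{LaS}.

Thus a factor $e^{o(t)}$ is $O(d_\lambda^\eps)$. This applies to the number of diagrams of a given size inside $\lambda$, which is $e^{O(\sqrt t)}$. There are also $e^{O(\sqrt t)}$ diagrams of level $t$, and $t\log(en/t)$ increases with $t$. Hence for fixed $s>0$
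\begin{equation}\label{zeta}
\sum_{t(\lambda)\ge T}d_\lambda^{-s}\le Cn^{1-cT},\qquad 1\le T\le\sqrt n.
\end{equation}

\subsection{Harmonic tensors}

Write $[n]=\{1,\dots,n\}$. Let $W_t$ be the space of functions on $[n]^t$ that vanish when two arguments coincide and have zero sum in each argument. Let $P_t$ be the orthogonal projection onto $W_t$. Put
$$K_t=\sum_{\lambda_1=n-t}d_\lambda\chi_\lambda .$$
Denote by $\cyc\sigma$ the number of cycles of a permutation $\sigma$.

\begin{lemma}\label{harm}
For $n\ge2t$ the $S_n\times S_t$-module $W_t$ contains $\bigoplus_{\mu\vdash t}V_{(n-t,\mu)}\otimes V_\mu$. If $t$ is fixed and $n$ is large, it equals this sum, and
$$|P_t(x,y)|\le C\prod_{i=1}^t\Bigl(\delta_{x_iy_i}+\frac1n\Bigr),\qquad
K_t(g)=\sum_{\sigma\in S_t}c_\sigma\tr(\sigma P_tg^{\otimes t}),$$
where $c_\sigma=O(n^{\cyc\sigma})$.
\end{lemma}

\begin{proof}
Let $D$ be the projection onto functions supported on injective tuples, and let $J_i\ge0$ be summation over the $i$-th argument. Then $W_t$ is the kernel of $L=\frac1n\sum_iDJ_iD$ on the image of $D$.

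This image is $\mathbb R[S_n/S_{n-t}]=\bigoplus V_\lambda\otimes V_\mu$, where $\mu\vdash t$ and $\lambda/\mu$ is a horizontal strip. On it $nL$ is right multiplication by $t+\sum_{i\le t<j}(ij)$. The eigenvalue on $V_\lambda\otimes V_\mu$ is $t+\operatorname{ct}\lambda-\operatorname{ct}\mu-\binom{n-t}2$, where $\operatorname{ct}$ is the sum of contents. It is zero for $\lambda=(n-t,\mu)$. For the other summands $\lambda_1=n-j$ with $j<t$, and it equals $(t-j)n+O(1)$.

So $P_t$ is $D$ times a polynomial in $L$ of bounded degree with bounded coefficients. The entrywise bound holds for $D$ and $L$, and it is preserved by sums and products. The formula for $K_t$ holds with $c_\sigma=\tr(\sigma P_t)/t!$, by orthogonality of the characters of $S_t$. The entrywise bound gives $c_\sigma=O(n^{\cyc\sigma})$.
\end{proof}

\subsection{Elements of finite order}

An action of a finite group on $[n]$ is called {\it $M$-bounded} if each subgroup $K$ has at most $Mn^{1/|K|}$ fixed points. The next lemma is a variant of estimates in \cite{FL,MSP}.

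\begin{lemma}\label{cyclic}
Fix $p\ge2$ and $\eps>0$. Let $x\in S_n$ satisfy $x^p=1$ and have $k_l$ cycles of length $l$. Then
$$|\chi_\lambda(x)|\le n^Cd_\lambda^{1/p+\eps}\prod_{l<p}\bigl(1+2t^{3/4}n^{-l/p}\bigr)^{k_l}.$$
If $x$ defines an $M$-bounded action of $\mathbb Z_p$, the product may be omitted.
\end{lemma}

\begin{proof}
Assume $t\ge1$, so that $r\le2\sqrt t$. Use the Giambelli formula $s_\lambda=\det(s_{(a_i|b_j)})$. Expand $s_{(a|b)}$ as $\sum_k(-1)^kh_{a+1+k}e_{b-k}$ if $a\ge b$, and as $\sum_k(-1)^kh_{a-k}e_{b+1+k}$ otherwise. This writes $\chi_\lambda$ as a signed sum of at most $r!(t+1)^r=e^{o(t)}$ characters. Each is induced from a linear character of a Young subgroup with parts $n_1\ge\dots\ge n_{2r}$, where $n_1\ge n-t$ and $\prod n_i!\ge\prod a_i!b_i!$.

The value of such a character at $x$ is bounded by the number of $x$-invariant colourings with $n_i$ points of colour $i$. With $\xi_i=(n_i/n)^{1/p}$, this number is at most
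$$\prod_i\xi_i^{-n_i}\prod_l\Bigl(\sum_i\xi_i^l\Bigr)^{k_l}.$$
By Stirling's formula and \eqref{dim}, the first product is at most $n^Cd_\lambda^{1/p+\eps}$. We have $\sum\xi_i^p=1$. For a proper divisor $l$ of $p$,
$$\sum_i\xi_i^l\le1+n^{-l/p}\sum_{i\ge2}\sqrt{n_i}\le1+2t^{3/4}n^{-l/p}.$$
In the $M$-bounded case $k_l\le Mn^{l/p}$, so the product in the statement is $e^{o(t)}$.
\end{proof}

\subsection{Pairs of involutions}

Let $C(s)$ be the centralizer of an involution $s\in S_n$. If $s$ has no fixed points, then $(S_n,C(s))$ is a Gelfand pair \cite[VII.2]{Mac}. In general, Pieri's rule then bounds the dimension of the invariants by the number of subdiagrams of $\lambda$ of size $n-\fix s$. Hence
\begin{equation}\label{rank}
\dim V_\lambda^{C(s)}\le Cd_\lambda^\eps .
\end{equation}

Throughout this subsection the dihedral group $D=\langle s,s'\rangle$ of order $2m$, $m\ge2$, acts on $[n]$. The action is $M$-bounded, and each of $s,s'$ has either no fixed points or at least $\sqrt n/M$ of them. Put $\beta=\frac12(1-\frac1m)$. Let $v,v'\in V_\lambda$ be unit vectors invariant under $C(s)$ and $C(s')$ respectively.

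\begin{lemma}\label{free}
If $D$ acts freely, then $|(v,v')|\le n^Cd_\lambda^{-\beta+\eps}$.
\end{lemma}

\begin{proof}
In each orbit of $D$ choose one orbit of $s's$, and let $A$ be their union. Both involutions exchange $A$ with its complement. The permutation $\sigma=s's|_A\in S_A$ has only cycles of length $m$, and $s'=\sigma s\sigma^{-1}$. Thus $(v,v')=\pm\omega(\sigma)$, where $\omega(g)=(gv,v)$.

For $\tau\in S_A$ the element $\tau\cdot s\tau s$ lies in $C(s)$. So the restriction of $\omega$ to $S_A$ is a positive definite class function:
$$\omega|_{S_A}=\sum_{\kappa\subset\lambda}w_\kappa\chi_\kappa/d_\kappa,\qquad w_\kappa\ge0,\quad\sum w_\kappa=1 .$$
Let $z_\tau$ be the order of the centralizer of $\tau$ in $S_A$. The double coset $C(s)\tau C(s)$ has $|C(s)|^2/(2^{\cyc\tau}z_\tau)$ elements \cite[VII.2]{Mac}, and $|C(s)|^2\ge n!$. Therefore
$$\E_{\tau\in S_A}\,2^{-\cyc\tau}\omega(\tau)^2\le\E_{g\in S_n}\,\omega(g)^2=1/d_\lambda .$$
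For fixed $y$ the average of $y^{\cyc\tau}$ is at most $n^C$. Since $|\omega|\le1$, H\"older's inequality gives
$$\sum_\kappa(w_\kappa/d_\kappa)^2=\E_{\tau\in S_A}\,\omega(\tau)^2\le n^Cd_\lambda^{-1+\eps}.$$
By lemma \ref{cyclic} and the inequality $w_\kappa\le w_\kappa^{1-1/m}$,
$$|\omega(\sigma)|\le n^Cd_\lambda^\eps\sum_\kappa(w_\kappa/d_\kappa)^{1-1/m}.$$
The sum has $O(d_\lambda^\eps)$ terms, and $\eps$ is arbitrary.
\end{proof}

\begin{lemma}\label{low}
Fix $L$. If $t\le L\sqrt n$, then $|(v,v')|\le C^td_\lambda^{-\beta}$.
\end{lemma}

\begin{proof}
The vector $v$ is fixed by more than $t$ disjoint transpositions, so $\lambda$ has fewer than $n-t$ rows. Hence $\lambda=(n-t,\mu)$. Assume $t\ge1$ and put $y=t/n$. By lemma \ref{harm}, we may regard $v$ as an $S_t$-equivariant function $[n]^t\to V_\mu$, supported on injective tuples, with zero sum in each argument. Choose an order on each $t$-element set $A\subset[n]$. Then $(v,v')=\sum_A(v(A),v'(A))$.

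{\it Lengths.} Suppose that $A$ consists of $p$ pairs of $s$, of $b$ fixed points of $s$, and of $l$ {\it loose} points, whose partners are outside $A$. Then $|v(A)|=a(p,b,l)$ depends only on these numbers. We claim that
\begin{equation}\label{length}
a(p,b,l)\le C^t\,y^{t/4+l/2}\,t^{b/4}.
\end{equation}
Let $f=\fix s$. For $l=0$ there are $\binom{(n-f)/2}p\binom fb\ge(n/3t)^p(\sqrt n/Mt)^b$ such sets, and \eqref{length} follows from $|v|=1$.

For $l>0$ apply the zero sum condition to an argument occupied by a loose point. The replacements that are again loose all give the same vector, by $C(s)$-invariance, and there are at least $n/2$ of them. Hence
$$a(p,b,l)\le\frac2n\bigl(t\,a(p+1,b,l-2)+f\,a(p,b+1,l-1)\bigr),$$
where terms that correspond to no set are omitted. As $f\le M\sqrt n$, induction on $l$ proves \eqref{length}, with an extra factor $(2+2M)^l$.

{\it Patterns.} Join the points of $[n]$ by $s$ and by $s'$. An orbit $O$ of $D$ becomes an alternating cycle, or a path with $|O|\le m$ whose ends are fixed by $s$ or $s'$. There are at most $Mn^{|O|/2m}$ orbits isomorphic to $O$.

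A {\it pattern} $\tau$ is an isomorphism class of pairs formed by an orbit $O_\tau$ and a nonempty subset of it. Let $|\tau|$ be the size of the subset. Let $b_\tau$ and $l_\tau$ be the numbers of its fixed and loose points, added over $s$ and $s'$. The number of patterns is bounded. Let $j_\tau$ be the number of orbits that meet $A$ in the pattern $\tau$. There are at most $C^t$ vectors $(j_\tau)$. Since $t^j/j!\le e^t$, the number of sets $A$ with a given vector is at most
\begin{equation}\label{count}
C^t\prod_\tau\bigl(n^{|O_\tau|/2m}/t\bigr)^{j_\tau}.
\end{equation}

{\it Angles.} Identify all orbits of the same pattern with one model. Then $A$ splits into boundedly many {\it columns}, $|\tau|$ columns of size $j_\tau$ for each $\tau$. The corresponding Young subgroup has index at most $C^t$ in $S_A$. So $V_\mu$ is an orthogonal sum of irreducible modules $\bigotimes V_\kappa$, with one factor for each column, and each of them has dimension at least $C^{-t}d_\mu$.

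The vector $v(A)$ is invariant under simultaneous permutations of two columns exchanged by $s$. It is also invariant under all permutations of a column of fixed or loose points. The same holds for $v'(A)$ and $s'$. Consider a summand in which both vectors have nonzero components. These components are tensor products of the canonical invariant vectors. The factors along a path of columns are trivial. The factors along a cycle of $2k$ columns are all equal to some $V_\kappa$, and this cycle contributes
$$d_\kappa^{1-k}=(d_\kappa^{2k})^{-\beta}d_\kappa^{1-k/m}\le(d_\kappa^{2k})^{-\beta}\,t^{j_\tau(1-k/m)}$$
to the cosine of the angle. Put $e_\tau=1-|\tau|/2m$ if $\tau$ is a whole cycle, and $e_\tau=0$ otherwise. We obtain
\begin{equation}\label{cos}
|(v(A),v'(A))|\le C^td_\mu^{-\beta}\,|v(A)|\,|v'(A)|\prod_\tau t^{e_\tau j_\tau}.
\end{equation}

By \eqref{length}--\eqref{cos},
$$|(v,v')|\le C^td_\mu^{-\beta}y^{t/2}\max_{(j_\tau)}\prod_\tau w_\tau^{j_\tau},\qquad
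w_\tau=n^{|O_\tau|/2m}\,y^{l_\tau/2}\,t^{b_\tau/4+e_\tau-1}.$$
In all cases $w_\tau\le y^{-|\tau|/2m}$:
\begin{itemize}
\item[$\circ$] for a whole cycle this is an equality;
\item[$\circ$] for a whole path, $l_\tau=0$, $b_\tau=2$ and $|\tau|\le m$;
\item[$\circ$] for a proper subset of a cycle, $l_\tau\ge2$ and $b_\tau=0$, so $w_\tau\le1$;
\item[$\circ$] for a proper subset of a path, $l_\tau\ge1$, $b_\tau\le2$ and $|O_\tau|\le m$, so $w_\tau\le1$.
\end{itemize}
Hence $|(v,v')|\le C^t(y^{-t}d_\mu)^{-\beta}$. Finally, $d_\lambda\le\binom ntd_\mu\le e^ty^{-t}d_\mu$.
\end{proof}

\begin{theorem}\label{angle}
Under the assumptions of this subsection, $|(v,v')|\le n^Cd_\lambda^{-\beta+\eps}$ for every $\lambda$.
\end{theorem}

\begin{proof}
There are at most $C\sqrt n$ points with a nontrivial stabilizer in $D$. Restrict $V_\lambda$ to the symmetric group of the other points. By Frobenius reciprocity, every constituent has dimension at least $n^{-C\sqrt n}d_\lambda$. If $L$ is large and $t\ge L\sqrt n$, this is at least $d_\lambda^{1-\eps}$ by \eqref{dim}, and we apply lemma \ref{free} to each constituent. If $t\le L\sqrt n$, we apply lemma \ref{low}; here $C^t\le d_\lambda^\eps$ by \eqref{dim}.
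\end{proof}

\section{Cuts of hyperbolic Klein surfaces}

In this section we cut $\Omega$ into a disc (subsection 3.1). We show that certain complexes glued from copies of this disc have negative Euler characteristic (subsection 3.2). This argument excludes some elements of $\Gamma$, and in subsection 3.3 we show that they are rare.

\subsection{The tiling}

Let $\Omega$ have cone points of orders $p_i$ and corners with angles $\pi/m_j$. Let $\chi_0$ be the Euler characteristic of the underlying surface. Then
$$\chi(\Gamma)=\chi_0-\sum_i\Bigl(1-\frac1{p_i}\Bigr)-\frac12\sum_j\Bigl(1-\frac1{m_j}\Bigr)<0 .$$
Choose a generic base point in $\Omega$. Draw from it two loops for each handle, a loop for each crosscap, an edge to each cone point, and an edge to a generic point of each boundary contour. Together with the boundary arcs, these curves cut $\Omega$ into a disc.

Their preimage defines a tiling of $\HH$, and $\Gamma$ acts simply transitively on the tiles. No edge is reversed by $\Gamma$, so we orient the edges invariantly. Every finite subgroup lies in a vertex stabilizer $\Gamma_v$. An edge stabilizer $\Gamma_e$ is trivial or is generated by a reflection. In the latter case $e$ is a {\it mirror edge}. Let $N$ be the least common multiple of the orders $|\Gamma_v|$.

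Let $o\in\HH$ be a lift of the base point, and let $|\gamma|$ be the edge distance from $o$ to $\gamma o$. For each $\gamma\in\Gamma$ fix an edge path that is shortest among those joining some vertex to its $\gamma$-image. Its length is at most $|\gamma|$.

\begin{definition}
An element $\gamma$ is called ordinary if it has infinite order and the stabilizer of its axis is $\langle\gamma\rangle$. All other elements are called special.
\end{definition}

Let $\gamma$ be ordinary. Then $\HH/\langle\gamma\rangle$ is an open annulus or M\"obius band, and the chosen path projects to a simple closed curve. Indeed, otherwise the projection splits into shorter simple cycles and backtracks. Their classes in $H_1=\mathbb Z$ lie in $\{0,\pm1,\pm2\}$ and have sum $1$. So one class is $\pm1$, contrary to minimality. Hence the $\langle\gamma\rangle$-translates of the path form an embedded line $\ell_\gamma\subset\HH$.

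\subsection{Glued complexes}

Fix $\sigma\in S_t$, $t\ge0$. Let $\Delta_\sigma$ be the $t$-sheeted covering of a tile, branched at one interior point with monodromy $\sigma$. It consists of $\cyc\sigma$ discs. Let $S$ be one of the $\Gamma$-complexes
$$\Gamma\times\Delta_\sigma\quad(t\ge1),\qquad
(\Gamma\times\Delta_\sigma)\sqcup(\Gamma\times_{\langle\gamma\rangle}\ell_\gamma)\quad(\gamma\text{ ordinary}).$$
The group $\Gamma$ acts freely on $S$, and $S$ maps equivariantly to $\HH$. The edges of $S$ are called {\it strands}. Let $S_e$ be the finite set of strands over an edge $e$. The $t$ strands that bound discs lying on one side of $e$ form a {\it bundle}.

\begin{definition}
A gluing $\pi$ is a $\Gamma$-invariant family of partitions $\pi_e$ of the sets $S_e$. It is called proper if no block is a singleton and no block contains two strands of one bundle.
\end{definition}

Identifying the strands of each block, together with their ends, we get a $\Gamma$-complex $X$. Let $|\pi_e|$ be the number of blocks divided by $|\Gamma_e|$. Let $\nu_v(\pi)$ be the number of vertices of $X$ over $v$ divided by $|\Gamma_v|$. The orbifold Euler characteristic of $X/\Gamma$ is
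$$\chi(\pi)=\sum_v\nu_v(\pi)-\sum_e|\pi_e|+\cyc\sigma .$$
Here and below, sums and products over $v$ and $e$ run over representatives of $\Gamma$-orbits.

\begin{theorem}\label{euler}
For a proper gluing, $\chi(\pi)\le-1/N$.
\end{theorem}

\begin{proof}
Since $N\chi(\pi)$ is an integer, it suffices to prove negativity. Let $\Gamma_0$ be a torsion-free normal subgroup of finite index. Then $\chi(X/\Gamma_0)=[\Gamma:\Gamma_0]\chi(\pi)$. Suppose that a component $Y$ of $X/\Gamma_0$ has $\chi(Y)\ge0$.

At most one disc is attached to each side of an edge of $Y$. Collapse discs through free edges as long as possible. The remaining discs, glued along edges only, form closed surfaces. They are branched coverings of $\HH/\Gamma_0$, so their Euler characteristics are negative. The complex $Y$ is homotopy equivalent to a wedge of these surfaces and of circles. As $\chi(Y)\ge0$, there are no surfaces, and $\pi_1(Y)$ is cyclic.

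If $Y$ contained no image of a line, each of its edges would have discs on both sides, and nothing would collapse. So, after a translation, a component $\widetilde Y$ of $X$ over $Y$ contains the line $\ell_\gamma$. Let $H\ni\gamma$ be the stabilizer of $\widetilde Y$. The group $H\cap\Gamma_0$ is a quotient of $\pi_1(Y)$. Thus $H$ is virtually cyclic and preserves the axis of $\gamma$. Since $\gamma$ is ordinary, $H=\langle\gamma\rangle$. Hence $\widetilde Y$ contains no other line.

The line $\ell_\gamma$ is embedded, so its strands can be glued only to strands of discs. Therefore $\widetilde Y$ contains discs. The tiles of $\HH/\langle\gamma\rangle$ covered by these discs form a finite nonempty set. Regard it as a chain modulo $2$. Across an edge outside $\ell_\gamma$, a covered tile is adjacent to a covered tile. So the boundary of the chain is either zero or the simple closed curve $\ell_\gamma/\langle\gamma\rangle$. The first is impossible because the surface is connected and noncompact. The second is impossible because this curve generates $H_1$.
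\end{proof}

\subsection{Special elements}

For proper powers in orientable surface groups, the next lemma is due to \cite{MPH}, and we follow their argument. The reduction to positive elements is due to Magee and de la Salle \cite{MS}.

\begin{lemma}\label{special}
Let $x\in\mathbb C[\Gamma]$ be self-adjoint. Then
$$\limsup_{p\to\infty}\Bigl(\sum_{\gamma\ \mathrm{special}}|x^p(\gamma)|\Bigr)^{1/p}\le\|\reg(x)\|.$$
\end{lemma}

\begin{proof}
Put $\rho=\|\reg(x)\|$. Assume first that the coefficients of $x$ are nonnegative. Call a factorization $\gamma=g_1\cdots g_r$ {\it aligned} if the points $g_1\cdots g_io$ lie, in this order, within a bounded distance of the geodesic $[o,\gamma o]$.

A path of length $O(p)$ in $\HH$ passes within $C\log p$ of each point of the geodesic between its ends \cite[III.H.1.6]{BH}. Apply this successively to the points of an aligned factorization, with $r$ bounded. Let $B$ be the sum of the elements of $\Gamma$ that move $o$ by at most $C\log p$, and put $y_a=Bx^aB$. We get
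\begin{equation}\label{split}
x^p(\gamma)\le\sum_{a_1+\dots+a_r=p}\ \prod_iy_{a_i}(g_i).
\end{equation}
Since $B$ has at most $p^C$ terms, $\|y_a\|_2\le p^C\rho^a$. Also $y_a(g)=y_a(g^{-1})$.

Let $\gamma$ be special, with $|\gamma|=O(p)$. Let $w$ be the point nearest to $o$ on the axis of $\gamma$, or on its fixed set if $\gamma$ has finite order. Choose $g$ with $go$ near $w$. Rotation angles and translation lengths in $\Gamma$ are bounded below. So for $\gamma\ne1$ the broken line $o,w,\gamma w,\gamma o$ stays within a bounded distance of $[o,\gamma o]$. This gives an aligned factorization of one of four kinds.
\begin{enumerate}
\item If $\gamma$ has finite order, then $\gamma=g\cdot u\cdot g^{-1}$, with $u$ in a fixed finite set.
\item If the axis is a mirror, then $\gamma=g\cdot u\cdot g^{-1}$, where $u$ preserves one of the finitely many mirrors passing near $o$. There are $O(p)$ choices of $u$.
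\item If $\gamma$ is a proper power, then $\gamma=g\cdot h\cdot h\cdot h^{k-2}\cdot g^{-1}$, with $2\le k=O(p)$.
\item If an element of $\Gamma$ reverses the axis, then $\gamma$ is a product of two involutions that reverse it. Their fixed points on the axis may be taken in $[w,\gamma w]$. So $\gamma=g\cdot h\cdot u\cdot h^{-1}\cdot h'\cdot u'\cdot h'^{-1}\cdot g^{-1}$, with $u,u'$ in a fixed finite set.
\end{enumerate}
These cases are exhaustive: outside (1), (2) and (4) the stabilizer of the axis acts on it faithfully by translations, so it is cyclic.

Sum \eqref{split} over each family. Each of the variables $g,h,h'$ occurs in two factors, and we apply the Cauchy--Schwarz inequality to it. We bound the other factors by $\|y_a\|_2$. The result is $p^C\rho^p$, as required.

For general $x\ne0$, fix $k$ and put $y=\sum_{j=1}^k\rho^{k-j}|x^j|$, with absolute values taken coefficientwise. Then $|x^p|\le C_ky^{\lceil p/k\rceil}$ coefficientwise. The group $\Gamma$ is hyperbolic, so it has the rapid decay property \cite{Ha}. This gives $\|\reg(y)\|\le Ck^C\|y\|_2\le Ck^{C+1}\rho^k$. Apply the first part to $y$ and let $k\to\infty$.
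\end{proof}

\section{Hurwitz field theory with loops}

In this section we write the Hurwitz field theory of \cite{AN} as a gauge theory on the tiling, where loops can be inserted (subsection 4.1). We estimate the diagrams of high level (subsection 4.2) and of bounded level (subsection 4.3). Then we make the estimates uniform (subsection 4.4) and prove the main theorem (subsection 4.5).

\subsection{Types and fields}

\begin{definition}
A type $\theta$ of degree $n$ is an isomorphism class of $\Gamma$-sets $F=\bigsqcup F_v$ over the set of vertices, with $|F_v|=n$, such that the fibres at the two ends of any edge $e$ are isomorphic $\Gamma_e$-sets. It is called $M$-balanced if

$1^\circ$ the action of each $\Gamma_v$ on $F_v$ is $M$-bounded;

$2^\circ$ for each mirror edge $e$, the number $f_e$ of fixed points of $\Gamma_e$ is either $0$ or at least $\sqrt n/M$;

$3^\circ$ if $\Gamma$ has no reflections, then the product of the signs of the rotations around the cone points of $\Omega$ is $1$.
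\end{definition}

Condition $3^\circ$ is necessary for the existence of a covering. The {\it free} type, in which all $\Gamma_v$ act freely, is balanced whenever $2N$ divides $n$. Below $\theta$ is $M$-balanced.

A {\it field} is a $\Gamma$-equivariant family of bijections $g_e:F_v\to F_w$, one for each edge $e$ from $v$ to $w$. Let $\E$ denote the average over all fields. Under it the $g_e$ from different orbits of edges are independent uniform isomorphisms of $\Gamma_e$-sets.

Let $R\in S_n$ be the holonomy around a tile. If $R=1$, the field is {\it flat}, and $\Gamma$ acts on its $n$ parallel sections. Every action of type $\theta$ arises in this way, and isomorphisms of actions correspond to the action of $\prod_v\Aut F_v$ on fields. So the uniform measure on flat fields induces the Hurwitz measure $\mathbf P$ on coverings.

Put $\eta=1$ if $\Gamma$ has reflections and $\eta=2$ otherwise. For a function $\Psi$ of a field define the {\it correlator}
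\begin{equation}\label{corr}
\langle\Psi\rangle=\frac{n!}\eta\,\E[\Psi\,1_{R=1}]=\frac1\eta\sum_\lambda d_\lambda\,\E[\Psi\chi_\lambda(R)].
\end{equation}
The Hurwitz number of the type $\theta$ is
\begin{equation}\label{hurw}
{\rm Hurw}(\theta)=\langle1\rangle\,\frac{\eta\prod_e|\Aut F_e|}{n!\prod_v|\Aut F_v|},
\end{equation}
where $F_e$ is the fibre at an end of $e$, regarded as a $\Gamma_e$-set.

For $\gamma\in\Gamma$ let $g_\gamma$ be the parallel transport along the path chosen in subsection 3.1, followed by $\gamma^{-1}$. Put $\Psi_\gamma=\fix g_\gamma-1$. On flat fields $\Psi_\gamma=\tr\varrho(\gamma)$.

\subsection{Diagrams of high level}

\begin{lemma}\label{high}
Let $1\le q\le n^{1/3}$. Let $Y$ be an event of positive probability that prescribes at most $q$ values of the maps $g_e$. Then
$$d_\lambda\,\bigl|\E[\chi_\lambda(R)\mid Y]\bigr|\le n^{Cq}d_\lambda^{\chi(\Gamma)/2}.$$
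\end{lemma}

\begin{proof}
Put $d=d_\lambda$. Write $A\lesssim B$ if $A\le n^{Cq}d^\eps B$ for each $\eps>0$, with $C$ depending on $\eps$. We regard permutations as operators on $V_\lambda$, and a bar denotes the expectation given $Y$. The operator, trace and Hilbert--Schmidt norms are $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$.

Let $G$ be the pointwise stabilizer of $O(q)$ points. The constituents of $V_\lambda|_G$ have dimension at least $n^{-Cq}d$, so there are at most $n^{Cq}$ of them. Hence an operator $A$ commuting with $G$ satisfies
\begin{equation}\label{comm}
\|A\|\lesssim d^{-1/2}\|A\|_2,\qquad\|A\|\lesssim d^{-1}\|A\|_1 .
\end{equation}
For $h$ uniform in $G$ and any operator $A$, Schur orthogonality gives
\begin{equation}\label{schur}
\|\E\,hAh\|_2\lesssim d^{-1}\|A\|_2,\qquad\|\E\tr(hA)h^{-1}\|_2\lesssim d^{-1}\|A\|_2 .
\end{equation}

The holonomy $R$ is a product of factors, one for each crosscap, handle, cone point and boundary contour. They are independent given $Y$. The mean of each factor commutes with the pointwise stabilizer of the points mentioned in $Y$, so \eqref{comm} applies to it. The variable of a non-mirror edge has the form $a=a_0h$, with $a_0$ fixed and $h$ uniform in a group $G$ as above.

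{\it A crosscap} gives $a^2=a_0ha_0h$. By \eqref{schur} and \eqref{comm}, its mean has norm $\lesssim d^{-1}$.

{\it A handle} gives $aba^{-1}b^{-1}$. Let $E_i$ be a Hilbert--Schmidt orthonormal basis of the commutant of the group $G$ belonging to $a$. It has at most $n^{Cq}$ elements, and $\|E_i\|\lesssim d^{-1/2}$. The mean equals
$$\sum_ia_0E_ia_0^{-1}\cdot\overline{\tr(bE_i^*)\,b^{-1}}.$$
By \eqref{schur} its Hilbert--Schmidt norm is $\lesssim d^{-3/2}$. So its norm is $\lesssim d^{-2}$.

{\it A cone point} of order $p$ gives $axa^{-1}$, with $x$ fixed. Let $G'\subset G$ be the pointwise stabilizer of an $x$-invariant set of $O(q)$ points. By lemma \ref{cyclic}, applied to the constituents of $V_\lambda|_{G'}$, the average of the $G'$-conjugates of $x$ has norm $\lesssim d^{-1+1/p}$. Averaging over $G$ does not increase the norm.

{\it A boundary contour} gives $aBa^{-1}$, where $B$ is the holonomy along its mirror edges. Consider a corner $v$, with $\Gamma_v=\langle s,s'\rangle$ of order $2m$. Remove from $F_v$ the $\Gamma_v$-orbits of the points mentioned in $Y$. The remaining set satisfies the assumptions of subsection 2.4, with $2M$ in place of $M$. Let $\Pi,\Pi'$ be the projections onto the invariants of the centralizers of $s,s'$ in the symmetric group of this set. The conditional laws of the two adjacent edge variables are invariant under these centralizers. So $\Pi\Pi'$ may be inserted at this corner into the product that expresses $\overline B$.

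Theorem \ref{angle} gives $\|\Pi\Pi'\|\lesssim d^{-\frac12(1-1/m)}$. In the same way, \eqref{rank} shows that the mean of any mirror edge variable has rank $\lesssim1$. Thus $\|\overline B\|_1\lesssim d^{-\frac12\sum(1-1/m_j)}$, with the sum over the corners of the contour. Averaging over $a$ does not increase the trace norm. By \eqref{comm}, the mean of $aBa^{-1}$ has norm $\lesssim d^{-1}\|\overline B\|_1$.

Multiplying these bounds, we get $d\,|\tr\overline R|\le d^2\|\overline R\|\lesssim d^{\chi(\Gamma)}$.
\end{proof}

\begin{corollary}\label{trunc}
Let $1\le q\le n^{1/3}$ and $1\le T\le\sqrt n$. Let $\Psi=1$, or $\Psi=\Psi_\gamma$ with $|\gamma|\le q$. Then
$$\Bigl|\langle\Psi\rangle-\sum_{t<T}\E[\Psi K_t(R)]\Bigr|\le n^{Cq-cT}.$$
\end{corollary}

\begin{proof}
The function $\fix g_\gamma$ is a sum of at most $n^{q+1}$ indicators of events $Y$. By lemma \ref{high} and \eqref{zeta}, the levels $t\ge T$ contribute at most $n^{Cq-cT}$ to \eqref{corr}. The diagrams of level $t<T$ are those in $K_t$ and their transposes.

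If there are no reflections, $R$ is even by $3^\circ$, and the transposes double the sum. If there is a mirror edge, the conditional law of its variable is invariant under more than $T$ disjoint transpositions. A transposed representation has no vector fixed by all of them, so it contributes zero.
\end{proof}

\subsection{Diagrams of bounded level}

\begin{theorem}\label{leading}
For fixed $t\ge1$ we have $\E K_t(R)=O(n^{-1/N})$. For fixed $t\ge0$ and a fixed ordinary $\gamma$ we have $\E[\Psi_\gamma K_t(R)]=O(n^{-1/N})$.
\end{theorem}

\begin{proof}
By lemma \ref{harm}, we must bound $n^{\cyc\sigma}\E[\Psi\tr(\sigma P_tR^{\otimes t})]$ for each $\sigma\in S_t$, where $\Psi$ is $1$ or $\Psi_\gamma$. Note that $\Psi_\gamma=\tr(P_1g_\gamma)$. The projections commute with permutations. So we may insert $P_t$ at every corner of the tile, and $P_1$ at every vertex of the path.

Let $S$ be the corresponding complex of subsection 3.2. Expanding the traces, we get a sum over the equivariant labellings of the ends of strands by points of $F$. The summand is a product of entries of the projections and of one factor for each orbit of edges. This factor is the indicator that $g_e$ carries the initial labels $x\in\Hom_{\Gamma_e}(S_e,F_v)$ to the terminal labels $y\in\Hom_{\Gamma_e}(S_e,F_w)$.

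We shall use the following consequence of $1^\circ$. For $K\subset\Gamma_v$ and a fixed finite $K$-set $A$,
\begin{equation}\label{hom}
|\Hom_K(A,F_v)|=O(n^{|A|/|K|}).
\end{equation}

{\it Edges.} The mean of the edge factor is the kernel of the orthogonal projection onto the $\Aut F_e$-invariant functions of $x$. For a $\Gamma_e$-invariant partition $\alpha$ of $S_e$, let $1_\alpha(x)$ be the indicator that $x$ is constant on the blocks. These functions form a basis of the invariants. For a mirror edge with $f_e=0$ we keep only those $\alpha$ on whose blocks $\Gamma_e$ acts freely.

By \eqref{hom} and $2^\circ$, the Gram matrix of this basis satisfies $G_{\alpha\alpha'}=O(n^{|\alpha\vee\alpha'|})$ and $G_{\alpha\alpha}\ge cn^{|\alpha|}$. Here $\vee$ is the finest common coarsening. The function $\frac12(|\alpha|+|\alpha'|)-|\alpha\vee\alpha'|$ is a metric, by semimodularity of the partition lattice. Normalizing the diagonal of $G$ and inverting by the Neumann series, we obtain
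$$\E\,1_{g_ex=y}=\sum_{\alpha,\alpha'}W_{\alpha\alpha'}1_\alpha(x)1_{\alpha'}(y),\qquad
W_{\alpha\alpha'}=O\bigl(n^{|\alpha\vee\alpha'|-|\alpha|-|\alpha'|}\bigr).$$
Thus our expectation is a finite sum, over pairs of gluings $(\pi,\pi')$, of terms $\prod_eW_{\pi_e\pi'_e}\prod_vA_v$. Here $A_v$ is the sum over the labels at $v$, with $\pi$ imposed at the initial ends and $\pi'$ at the terminal ends.

{\it Vertices.} The kernels of the projections vanish when two arguments on one side coincide, and they have zero sum in each argument. Hence the term vanishes unless $\pi$ is proper.

The partitions imposed at the ends generate an equivalence relation on the vertices of $S$ over $v$. Let $\nu_v(\pi,\pi')$ be the number of its classes divided by $|\Gamma_v|$. Bound the projections by lemma \ref{harm} and expand the products. Then each orbit of vertices of $S$ either forces two labels to be equal, or is cut and gives a factor $1/n$. A cut adds at most $|\Gamma_v|$ classes. So \eqref{hom} gives $A_v=O(n^{\nu_v(\pi,\pi')})$.

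Replace $\pi'$ by $\pi\vee\pi'$. Each merger of two blocks removes at most one class. Then replace $\pi\vee\pi'$ by $\pi$, which can only add classes. Hence
$$\sum_v\nu_v(\pi,\pi')\le\sum_v\nu_v(\pi)+\sum_e\bigl(|\pi'_e|-|\pi_e\vee\pi'_e|\bigr).$$
So the term, multiplied by $n^{\cyc\sigma}$, is $O(n^{\chi(\pi)})$. Theorem \ref{euler} completes the proof.
\end{proof}

Taking a large constant $T$ in corollary \ref{trunc}, we obtain the asymptotics of the Hurwitz numbers \eqref{hurw}.

\begin{corollary}\label{mass}
We have $\langle1\rangle=1+O(n^{-1/N})$. In particular, every $M$-balanced type of large degree is realized by a covering.
\end{corollary}

\subsection{Interpolation between types}

For $y\in\mathbb C[\Gamma]$ let $\|y\|_*$ be the supremum of its norms in all unitary representations. Functions on $\Gamma$ are extended to $\mathbb C[\Gamma]$ linearly.

We shall use two consequences of the Markov brothers' inequalities, as in \cite{CGTV}. Let a polynomial of degree at most $D$ be bounded by $1$ on a $(b/4D^2)$-dense subset of $[0,b]$. Then it is bounded by $2$ on $[0,b]$, and by $2e^2$ on the complex disc $|z|\le b/D^2$.

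\begin{theorem}\label{master}
For every $M$-balanced type of large degree $n$ there are functions $u_0,\dots,u_N$ on $\Gamma$, vanishing on ordinary elements, with the following property. If $q\ge1$ and $y$ is supported in the ball $|\gamma|\le q$, then $|u_j(y)|\le Cq^C\|y\|_*$ and
$$\Bigl|\langle\tr\varrho(y)\rangle-\sum_{j=0}^Nn^{1-j/N}u_j(y)\Bigr|\le Cq^Cn^{-1/N}\|y\|_* .$$
\end{theorem}

\begin{proof}
Denote the given type by $\theta^*$ and its degree by $n^*$. We include it in a family.

{\it The family.} Consider the types of all degrees that have $f_e=0$ whenever $\theta^*$ does. Under disjoint union they form the monoid of nonnegative integer solutions of a linear system, which is finitely generated. Choose as generators the free type $\theta_0$ of degree $N$ and some nonfree types $\theta_1,\dots,\theta_r$. Only finitely many monoids occur, so all constants remain uniform.

Let $1/a_i$ be the largest order of a point stabilizer in $\theta_i$. For a degree $n$ and a vector $\kappa\in\mathbb R^r$ put
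$$z=n^{-1/N},\qquad\theta(z,\kappa)=k_0\theta_0+\sum_{i\ge1}k_i\theta_i,\qquad k_i=\kappa_in^{a_i},$$
where $k_0$ is determined by the degree. By $1^\circ$, $\theta^*=\theta(z^*,\kappa^*)$ with $0\le\kappa_i^*\le M$.

As $a_i\le1/2$, the quantity $f_e/\sqrt n$ is a polynomial in $z,\kappa$ with nonnegative coefficients. Let $\varphi_e$ be its value at $(0,\kappa^*)$. If $f_e(\theta^*)\ne0$, then $\varphi_e\ge1/2M$, because $n^*$ is large. Call $(z,\kappa)$ a {\it grid point} if $\kappa\in\kappa^*+[0,c/q]^r$ and $n,k_1,\dots,k_r\in2N\mathbb Z$. Then $k_0$ is even. So the grid points of large degree are $M'$-balanced types, for a constant $M'$.

{\it Rationality.} Assume $\|y\|_*=1$. Then $\sum|y(\gamma)|\le C^q$. Put
$$\Phi_y=\frac1n\sum_\gamma y(\gamma)\sum_{t<T}\E[\Psi_\gamma K_t(R)],\qquad T=C_1q.$$
By corollary \ref{trunc}, for a large constant $C_1$ we have
\begin{equation}\label{approx}
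\bigl|\langle\tr\varrho(y)\rangle-n\Phi_y\bigr|\le1/n
\end{equation}
for all $M'$-balanced types of degree $n\ge n_1=Cq^C$.

The character $\chi_{(n-t,\mu)}(g)$ is a polynomial in the $\fix g^k$, independent of $n$. Its degree is at most $t$ if $\fix g^k$ has weight $k$ \cite[I.7]{Mac}. So $n\Phi_y$ is a linear combination of means of products of numbers of fixed points, taken along paths of total length $L=O(q)$. The coefficients are polynomials in $n$ of degree less than $T$.

Sort the trajectories of the fixed points by their coincidences. Each mean becomes a sum of terms
$$\prod_v\operatorname{emb}(A_v,F_v)\Big/\prod_e\operatorname{emb}(A_e,F_e),$$
over a list that is the same for the whole family. Here $A_v$ and $A_e$ are $\Gamma_v$-sets and $\Gamma_e$-sets of size $O(q)$, and $\operatorname{emb}$ counts equivariant embeddings. Each $\operatorname{emb}$ is a constant times a product of falling factorials of orbit numbers. As a common denominator take the product $Q(z,\kappa)$, over the edges $e$ and $0\le i<L$, of the factors
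$$1-\frac in\qquad\text{or}\qquad\Bigl(1-\frac{f_e+2i}n\Bigr)\frac{f_e-i}{\varphi_e\sqrt n},$$
for non-mirror and mirror edges respectively. The last fraction is omitted if $f_e=0$. Then $Q\Phi_y$ is a polynomial in $z$, $z^{-1}$ and $\kappa$, of degree $O(q)$. Moreover, $1/2\le|Q|\le2$ for complex $|z|\le c/q^2$ and $\kappa\in\kappa^*+[0,c/q]^r$.

{\it Interpolation.} For fixed $n$ the grid in $\kappa$ has mesh $O(z)$. Enlarge $n_1=Cq^C$ and apply the Markov inequality in each variable $\kappa_i$. For $n\in2N\mathbb Z$, $n\ge n_1$, we get
\begin{equation}\label{grid}
|\Phi_y(z,\kappa^*)|\le C\max_{\kappa\text{ in the grid}}|\Phi_y(z,\kappa)| .
\end{equation}
The right side is bounded, by \eqref{approx} and corollary \ref{mass}. Hence $Q\Phi_y(z,\kappa^*)$ has no negative powers of $z$. The points $z=n^{-1/N}$ just used are $O(b/n_1)$-dense in $[0,b]$, where $b=n_1^{-1/N}$. Applying the Markov inequalities in $z$, we see that $\Phi_y(z,\kappa^*)$ is holomorphic and bounded by $C$ in a disc of radius $\delta=cq^{-C}$.

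Let $u_j(y)$ be its Taylor coefficients. Cauchy's estimates give the bound on $u_j(y)$. If $z^*\le\delta/2$, they also bound the Taylor remainder by $Cq^C(z^*)^{N+1}$, and the required inequality follows from \eqref{approx}. If $z^*>\delta/2$, then $n^*\le Cq^C$ and the inequality is trivial.

It remains to check two properties of $u_j(\gamma)$, $j\le N$. They do not depend on $q$. Indeed, by \eqref{approx} two truncations of $\Phi_\gamma$ differ by $O(z^{N+1})$ on the grid, and \eqref{grid} applies to their difference. They vanish for ordinary $\gamma$. Indeed, by theorem \ref{leading}, $\Phi_\gamma=O(z^{N+1})$ on the grid, and \eqref{grid} applies again.
\end{proof}

\subsection{From correlators to strong convergence}

\begin{theorem}\label{main}{\bf(Main)}
Let $\Gamma$ be a cocompact discrete group of isometries of $\HH$. Consider any sequence of $M$-balanced types of degrees $n\to\infty$, and choose a homomorphism $\Gamma\to S_n$ of each type uniformly at random. Then for every $x\in\mathbb C[\Gamma]$
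$$\|\varrho(x)\|\longrightarrow\|\reg(x)\|\quad\text{in probability}.$$
The same holds for $x$ with matrix coefficients. Moreover, for self-adjoint $x\in\mathbb C[\Gamma]$ and $0<\delta<1$,
$$\mathbf P\bigl(\|\varrho(x)\|\ge\|\reg(x)\|+\delta\bigr)\le C\delta^{-C}n^{-1/N},$$
where $C$ depends only on $\Gamma$, $M$ and $x$.
\end{theorem}

\begin{proof}
We argue as in \cite{CGTV}. Let $x$ be self-adjoint. Assume $\|x\|_*\le1$ and put $\rho=\|\reg(x)\|$. Expand a smooth function $h$ on $[-1,1]$ in Chebyshev polynomials, and apply theorem \ref{master} to each of these polynomials in $x$. We find that the functionals $h\mapsto u_j(h(x))$ extend to distributions $\nu_j$ supported in $[-1,1]$. For some constant $k$ they satisfy
$$\Bigl|\langle\tr h(\varrho(x))\rangle-\sum_{j=0}^Nn^{1-j/N}\nu_j(h)\Bigr|\le Cn^{-1/N}\|h\|_{C^k}.$$

The function $u_j$ vanishes on ordinary elements and grows at most polynomially in $|\gamma|$. By lemma \ref{special}, $\limsup|u_j(x^p)|^{1/p}\le\rho$. A compactly supported distribution whose moments satisfy this bound is supported in $[-\rho,\rho]$ \cite[\S4]{CGTV}. Take $h\ge0$ that vanishes near $[-\rho,\rho]$, equals $1$ outside $(-\rho-\delta,\rho+\delta)$, and has $\|h\|_{C^k}\le C\delta^{-k}$. Then all $\nu_j(h)$ vanish, and the probability estimate follows from corollary \ref{mass}.

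Apply this estimate to the elements $x^*x$ with Gaussian rational coefficients. Any subsequence of our sequence has a further subsequence along which, almost surely, $\limsup\|\varrho(x)\|\le\|\reg(x)\|$ for all $x$. Then $\varrho$ defines a unital $*$-homomorphism from $C^*_r(\Gamma)$ to any nonprincipal ultraproduct of the corresponding matrix algebras. The group $\Gamma$ is linear and has no nontrivial amenable normal subgroup, so $C^*_r(\Gamma)$ is simple \cite{BKKO}. Hence this homomorphism is injective. So it is isometric, also on matrices over $C^*_r(\Gamma)$.
\end{proof}

\section{Random coverings}

In this section we apply the main theorem to the Laplacian (subsection 5.1), to coverings without prescribed ramification (subsection 5.2) and to tiled surfaces (subsection 5.3).

\subsection{Spectral gap}

A covering of $\Omega$ is a hyperbolic orbifold. Its Laplace spectrum, with Neumann conditions on the mirrors, consists of the spectrum of $\Omega$ and of the {\it new} eigenvalues. The latter belong to the $\varrho$-equivariant functions on $\HH$.

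\begin{corollary}\label{gap}
Under the assumptions of theorem \ref{main}, the smallest new eigenvalue tends to $1/4$ in probability. In particular, the covering is connected with probability tending to $1$.
\end{corollary}

\begin{proof}
The passage from strong convergence to the spectrum goes back to \cite{HM}. Let $k(u,w)$ be the heat kernel of $\HH$ at time $1$. On $\varrho$-equivariant functions the heat operator is $\sum_\gamma A_\gamma\otimes\varrho(\gamma)$, where $A_\gamma$ acts on $L^2$ of a tile with kernel $k(u,\gamma w)$. The $A_\gamma$ are compact, and $\sum\|A_\gamma\|<\infty$ by the Gaussian decay of $k$. So this operator is approximated, uniformly in $\varrho$, by finite sums with matrix coefficients. By theorem \ref{main} its norm tends to that of $\sum A_\gamma\otimes\reg(\gamma)$. This is the heat operator on $L^2(\HH)$, whose norm is $e^{-1/4}$.
\end{proof}

\subsection{Uniformly random homomorphisms}

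\begin{theorem}\label{uniform}
Let $\Gamma$ be a cocompact discrete group of isometries of $\HH$ without reflections. Then a uniformly random element of $\Hom(\Gamma,S_n)$ converges strongly, and the smallest new eigenvalue tends to $1/4$ in probability. The same holds for the action on the cosets of a uniformly random subgroup of index $n$.
\end{theorem}

\begin{proof}
It suffices to show that the type is $M$-balanced with probability tending to $1$, for some $M$. The last claim then follows from connectedness.

Let the $x_i$ be independent uniform solutions of $x_i^{p_i}=1$ in $S_n$. They define a random type. The type of a uniform homomorphism has this distribution reweighted by
$$\langle1\rangle=\frac12\sum_\lambda d_\lambda^{\chi_0}\prod_i\frac{\chi_\lambda(x_i)}{d_\lambda}.$$
This is the Frobenius--Schur formula; see \cite{LiS}.

The cycle counts $k_l$, $l\mid p$, of a uniform solution of $x^p=1$ are independent Poisson variables with means $\xi^l/l$, conditioned on $\sum lk_l=n$. Take $\xi$ with $\sum_{l\mid p}\xi^l=n$, so that $\xi\le n^{1/p}$. Then the conditioning event has probability at least $c/\sqrt n$, by Hayman's asymptotic formula for the coefficients of the exponential of a polynomial \cite{Hay}. This has two consequences. For large $M$, the event $\mathcal B$ that $1^\circ$ fails has probability $O(e^{-n^c})$. Also, lemma \ref{cyclic} and the generating function of the Poisson law bound the mean of $|\chi_\lambda(x_i)|$ by $n^Cd_\lambda^{1/p_i+\eps}$.

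Split the sum over $\lambda$ at a constant level $T$. By \eqref{zeta}, the mean of $\langle1\rangle1_{\mathcal B}$ is $O(n^{2T}e^{-n^c}+n^{C-cT})$. Thus it decays faster than any power of $n$.

On the other hand, the type is balanced with probability at least $n^{-C}$. Indeed, suppose that $1^\circ$ holds and $3^\circ$ fails. Then some $p_i$ is even, and we replace one $p_i$-cycle of $x_i$ by fixed points. This restores $3^\circ$, at most doubles $M$, and is at most $n^{p_i}$-to-one. On balanced types $\langle1\rangle\ge1/2$, by corollary \ref{mass}. So, after $M$ is doubled, the reweighted probability of $\mathcal B$ tends to zero.
\end{proof}

{\bf Remark.} For groups with reflections we treat prescribed balanced types only. We make no claim about the uniform measure on all of $\Hom(\Gamma,S_n)$ in that case.

\subsection{Tiled surfaces}

Let $1/p+1/q<1/2$. A {\it map of type $\{p,q\}$} is a closed connected surface glued from $p$-gons, with $q$ corners at each vertex. Taking regular hyperbolic $p$-gons with angles $2\pi/q$ makes it a smooth hyperbolic surface. A map is {\it rooted} if one of its flags is marked.

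\begin{corollary}
Choose uniformly a rooted map of type $\{p,q\}$ with a given number of faces, either among all maps or among the orientable ones. Let this number tend to infinity through the values for which such maps exist. Then the first positive eigenvalue of the surface tends to $1/4$ in probability.
\end{corollary}

\begin{proof}
Let $\Gamma$ be the group generated by the reflections in the sides of the triangle with angles $\pi/2,\pi/p,\pi/q$. In the orientable case take its rotation subgroup instead. Rooted maps correspond to torsion-free subgroups of $\Gamma$ of a given index, that is, to pointed connected coverings of the free type. So corollary \ref{gap} controls the new eigenvalues. The other eigenvalues are Neumann or Dirichlet eigenvalues of the triangle. The nonzero ones are at least $1/4$. For Neumann conditions this is proved in \cite[\S8.1]{Bu}, and for Dirichlet conditions it holds in any domain of $\HH$.
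\end{proof}

\end{document}
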